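\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\title{Periodic optimization of smooth functions over hyperbolic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A maximizing measure of a function is an invariant measure that gives it the largest possible average. Yuan and Hunt conjectured that over a hyperbolic set a typical smooth function is maximized by a periodic orbit. We prove this in every $C^r$ topology, $2\le r\le\infty$, when the range of the contraction rates is disjoint from the range of the expansion rates. This includes every basic set of a volume preserving $C^2$ diffeomorphism in dimension three. Over an arbitrary basic set, and for finite $r$, we show that the maximizing measure of a typical function is periodic or linearly recurrent.
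\end{abstract}

\maketitle

\section{Introduction}

A chaotic dynamical system has a very large set of invariant measures, but those that solve a variational problem tend to be simple. For instance, the trigonometric polynomials of degree one are maximized over the doubling map by Sturmian measures, and almost all of them by periodic orbits \cite{Bou}. On the basis of numerical experiments, Hunt and Ott \cite{HO} proposed that optimal orbits are typically periodic. Yuan and Hunt \cite{YH} conjectured that this holds for a generic smooth function over any Axiom A or expanding system. See \cite{Boc,Jen} for surveys.

We consider this conjecture for invertible systems and for functions of high regularity. Throughout, $f$ is a $C^2$ diffeomorphism of a closed manifold $M$, and $\Lambda$ is a finite disjoint union of {\em basic sets}, that is, of compact, transitive, locally maximal hyperbolic sets. The non-wandering set of an Axiom A diffeomorphism is an example. For a continuous function $\varphi$ we let $\beta(\varphi)$ be the maximum of $\int\varphi\,d\nu$ over all invariant probability measures $\nu$ on $\Lambda$, and we call a measure {\em maximizing} if it attains this value.

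For an ergodic measure $\mu$ on $\Lambda$, let $I^u(\mu)$ be the convex hull of its positive Lyapunov exponents, and let $I^s(\mu)$ be the convex hull of the absolute values of the negative ones. A subset of $C^r(M)$ is {\em prevalent} \cite{HSY} if there is a compactly supported probability measure that gives full measure to each of its translates. Our main result proves the conjecture whenever the two intervals do not meet.

\begin{thmx}\label{thm:A}
Suppose that $I^s(\mu)\cap I^u(\mu)=\emptyset$ for every ergodic measure $\mu$ on $\Lambda$, and let $r\in\{2,3,\dots,\infty\}$. The set of functions that have a unique maximizing measure, supported on a periodic orbit, contains an open and dense subset of $C^r(M)$. If $r$ is finite, this set is also prevalent.
\end{thmx}

The hypothesis holds if $\dim E^s=1$, $\dim E^u\geq2$ and $|\det Df|\le1$, because the contraction rate is then at least the sum of the expansion rates. Applying this to $f$ or to $f^{-1}$, we obtain the conjecture for {\em every basic set of a volume preserving diffeomorphism of a three-manifold}, and for {\em every volume preserving codimension one Anosov diffeomorphism in dimension at least three}. The diffeomorphism is fixed. It need not be generic, and it need not be conformal on either bundle.

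Theorem~\ref{thm:A} is deduced from a description of typical maximizing measures that requires no assumption on $\Lambda$. A subshift is {\em linearly recurrent} if there is $K$ such that, for all $m$, each of its words of length $Km$ contains all of its words of length $m$. It then has at most $Km$ words of length $m$, which is the lowest order of growth possible for an infinite subshift.

\begin{thmx}\label{thm:B}
Let $\Lambda$ be arbitrary and let $2\le r<\infty$. A prevalent function in $C^r(M)$ has a unique maximizing measure $\mu$. Either $\mu$ is supported on a periodic orbit, or both of the following hold:
\begin{itemize}
\item the restriction of $f$ to the support of $\mu$ is conjugate to a linearly recurrent subshift, all of whose cylinders have rational measure;
\item $I^s(\mu)\cap I^u(\mu)\neq\emptyset$.
\end{itemize}
\end{thmx}

We do not know whether the second alternative can be removed. Thus the conjecture is not settled here when the two ranges overlap; in that case Theorem~\ref{thm:B} confines a possible counterexample to a narrow class of sets.

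Much more is known in low regularity. Bressaud and Quas \cite{BQ} showed that every closed invariant subset of a shift is approximated by periodic orbits at a superpolynomial rate, and Morris \cite{Mor} deduced that generic H\"older functions have maximizing measures of zero entropy. Contreras \cite{Con} proved generic periodicity for Lipschitz functions over expanding maps. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} treated H\"older and $C^1$ functions over a class of systems that includes Anosov diffeomorphisms and Axiom A attractors. These last proofs select a periodic orbit and penalize the distance to it, and such a perturbation is not small in $C^r$ when $r$ is large. For super-continuous functions on shifts, see \cite{QS,BZ}.

The closest earlier work that we know is that of Gao, Shen and Zhang \cite{GSZ}, who proved typical periodic optimization for $C^r$, $C^\infty$ and analytic functions over analytic expanding maps of the circle, following \cite{GS}. Like them, we exploit the convexity of $\beta$ instead of selecting the orbit in advance. The one-dimensional geometry is not available to us, and two arguments take its place. The first is symbolic: if the words of length $\kappa m$ in a minimal subshift determine the frequencies of the words of length $m$, then the subshift is linearly recurrent. The second uses contraction along stable manifolds to improve a matching between two periodic orbits. It can be seen as a metric version of the absence of cycles in extension graphs, a condition studied in \cite{BDD}.

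In Section~\ref{sec:prelim} we recall the facts that we need about sub-actions and codings. In Section~\ref{sec:random} we introduce the random perturbation and prove two estimates for it. Linear recurrence is established in Section~\ref{sec:complexity}. In Section~\ref{sec:periodic} we rule out infinite supports with disjoint ranges of rates, and we complete the proofs of both theorems.

\section{Preliminaries}\label{sec:prelim}

We embed $M$ in the unit ball of $\mathbb R^q$, with coordinates $\zeta_1,\dots,\zeta_q$, and write $|x-y|$ for the Euclidean distance. We fix $\chi>0$ such that local stable manifolds are contracted by $f^j$, and local unstable manifolds by $f^{-j}$, by a factor $Ce^{-\chi j}$. For nearby $x,y\in\Lambda$ we set $[x,y]=W^u_{\rm loc}(x)\cap W^s_{\rm loc}(y)$. This point has the past of $x$ and the future of $y$. We refer to \cite{KH} for expansivity and shadowing. The positive constants $C,c$ may change from line to line.

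\subsection{Sub-actions}
We use the following form of the Ma\~n\'e--Conze--Guivarc'h lemma.

\begin{theorem}[\cite{LT,ST}]\label{thm:subaction}
If $\varphi$ is Lipschitz, there is a H\"older function $u$ on $\Lambda$ such that
\[
\delta:=\beta(\varphi)-\varphi+u\circ f-u\geq0\quad\text{on }\Lambda.
\]
\end{theorem}

An invariant measure is therefore maximizing if and only if $\delta$ vanishes on its support. If the maximizing measure $\mu$ is unique, then its support carries no other invariant measure, and so it is minimal.

\subsection{Coding of minimal sets}
Let $Z$ be a two-sided subshift, with shift map $\sigma$. We denote by $\mathcal L_m$ its set of words of length $m$, and put $p(m)=\#\mathcal L_m$. The {\em Rauzy graph} $G_m$ has vertex set $\mathcal L_m$ and edge set $\mathcal L_{m+1}$, each edge going from its prefix to its suffix. Its bi-infinite paths form a subshift of finite type $Z_m\supset Z$, and its closed paths give the periodic points of $Z_m$. We let $g(m)$ be the length of the shortest closed path; this is a non-decreasing function of $m$. Two occurrences of a word of length $m$ in a point of $Z_m$ are at least $g(m)$ apart.

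\begin{theorem}[\cite{BQ}]\label{thm:BQ}
For every non-empty subshift, $g(m)=e^{o(m)}$.
\end{theorem}

The next lemma is standard.

\begin{lemma}\label{lem:coding}
Let $Z\subset\Lambda$ be minimal and let $\varepsilon>0$. There is a compact invariant set $X$ with $Z\subset X\subset\Lambda$, lying within $\varepsilon$ of $Z$, on which $f$ is conjugate to a one-step subshift of finite type, in such a way that points with the same symbol at time $0$ are within $\varepsilon$ of each other.
\end{lemma}

\begin{proof}
Minimal sets of expansive homeomorphisms are zero-dimensional \cite{Man}. Itineraries with respect to a fine clopen partition thus identify $Z$ with a subshift. For large $R$, each sequence in $Z_R$ is the itinerary of a pseudo-orbit in $Z$ with very small jumps. This pseudo-orbit is shadowed by a unique orbit in $\Lambda$, which has the same itinerary with respect to disjoint neighbourhoods of the elements of the partition. This embeds $Z_R$ in $\Lambda$. Now take $R$ large and use centred blocks as the new symbols.
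\end{proof}

We always take $\varepsilon$ small, and identify $X$ and $Z$ with their codings. If $x_0=y_0$, then $[x,y]$ is the sequence equal to $x$ on $(-\infty,0]$ and to $y$ on $[0,\infty)$. By hyperbolicity, and because $f^{\pm1}$ are Lipschitz, there is $B>0$ such that for $x,y\in X$,
\begin{equation}\label{eq:holder}
\begin{array}{ll}
|x-y|\le Ce^{-\chi j}&\text{if $x$ and $y$ agree on $[-j,j]$},\\[2pt]
|x-y|\ge ce^{-Bj}&\text{otherwise}.
\end{array}
\end{equation}

For an open set $V$, let $\rho(V)\geq 0$ be the upper exponential growth rate in $n$ of the number of periodic points in $\Lambda$ of period at most $n$ whose orbits lie in $V$. Let $\mathcal V$ be the family of finite unions of elements of a countable base of $M$. An orbit that stays close enough to $Z$ has an itinerary in $Z_R$, and is determined by it. Since $h_{\rm top}(Z_R)\to h_{\rm top}(Z)$, it follows that
\begin{equation}\label{eq:rho}
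\inf\{\rho(V):Z\subset V\in\mathcal V\}\le h_{\rm top}(Z).
\end{equation}

\subsection{Stability of periodic maximizing measures}
The following observation goes back to \cite{YH}.

\begin{lemma}\label{lem:lock}
Suppose that the measure $\mu_O$ on a periodic orbit $O$ maximizes $\varphi$. Let $\theta\geq0$ be a smooth function that vanishes exactly on $O$. Then $\mu_O$ is the unique maximizing measure of $\varphi-\theta+\psi$ whenever $\|\psi\|_{C^1}$ is small enough.
\end{lemma}

\begin{proof}
Let $U$ be a small neighbourhood of $O$. The $j$-th point of an orbit segment of length $n$ in $U$ is within $Ce^{-\chi\min(j,n-j)}$ of the corresponding point of $O$. So the sum of $\psi-\int\psi\,d\mu_O$ along the segment is $O(\|\psi\|_{C^1})$. By the ergodic theorem,
$|\int\psi\,d(\nu-\mu_O)|\le C\|\psi\|_{C^1}\,\nu(M\setminus U)$
for every invariant $\nu$. Hence
\[
\int(\varphi-\theta+\psi)\,d(\nu-\mu_O)\le\Big(C\|\psi\|_{C^1}-\min_{M\setminus U}\theta\Big)\nu(M\setminus U),
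\]
and $\nu(M\setminus U)>0$ unless $\nu=\mu_O$.
\end{proof}

\section{Random perturbations}\label{sec:random}

Fix $2\le r<\infty$. For each $n\geq1$ choose a smooth partition of unity $\mathcal B_n$ on $M$, consisting of at most $C2^{qn}$ functions, with supports of diameter at most $2^{-n}$ and with $C^r$ norms at most $C2^{rn}$. Let $\mathcal F_n$ be the family of functions $b,b\zeta_1,\dots,b\zeta_q$, where $b\in\mathcal B_n$. Given any $\varphi_0\in C^r(M)$, we put
\[
\varphi=\varphi_0+\sum_{n\geq1}a_n\sum_{\xi\in\mathcal F_n}t_{n,\xi}\,\xi,\qquad a_n=2^{-(r+q+1)n},
\]
where the $t_{n,\xi}$ are independent and uniform on $[-1,1]$. The law of $\varphi-\varphi_0$ does not depend on $\varphi_0$, and its support is a compact subset of $C^r(M)$ that contains $0$. So a Borel property that holds almost surely, for every $\varphi_0$, holds on a prevalent and dense set.

\subsection{Almost maximizing measures}

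\begin{lemma}\label{lem:stability}
Let $\alpha=1/(r+4q+4)$. Almost surely $\varphi$ has a unique maximizing measure $\mu$, and there is $C$ such that
\[
\Big|\int F\,d(\nu-\mu)\Big|\le C\,\mathrm{Lip}(F)\Big(\beta(\varphi)-\int\varphi\,d\nu\Big)^{\alpha}
\]
for every invariant probability measure $\nu$ on $\Lambda$ and every Lipschitz function $F$.
\end{lemma}

\begin{proof}
Fix $\xi\in\mathcal F_n$, and regard $\beta(\varphi)$ as a function $\beta(t)$ of $t=t_{n,\xi}\in\mathbb R$, the other coefficients being fixed. This function is convex and $a_n$-Lipschitz. Hence for $h>0$,
\[
Q(t)=\frac{\beta(t+h)+\beta(t-h)-2\beta(t)}{h}\geq0
\quad\text{satisfies}\quad\int_{\mathbb R}Q\le 2a_nh.
\]
If $\int\varphi\,d\nu\geq\beta(t)-\eta$, then $\beta(t\pm h)\geq\beta(t)-\eta\pm ha_n\int\xi\,d\nu$. So for all such $\nu$ the number $a_n\int\xi\,d\nu$ lies in a fixed interval of length $Q(t)+2\eta/h$.

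Take $\gamma=2^{-(q+1)n}$, $h=\gamma^2$ and $\eta=a_n\gamma^3=2^{-n/\alpha}$. The event $Q(t)>a_n\gamma$ has probability at most $\gamma$, and the sum of these probabilities over all $n$ and $\xi$ is finite. Thus almost surely, for all large $n$, if $\mu$ is maximizing and $\int\varphi\,d\nu\geq\beta(\varphi)-2^{-n/\alpha}$, then $|\int b\,d(\nu-\mu)|\le3\gamma$ for all $b\in\mathcal B_n$.

Up to an additive constant, a $1$-Lipschitz function $F$ is uniformly within $2^{-n}$ of a combination of the elements of $\mathcal B_n$ with bounded coefficients. Therefore $|\int F\,d(\nu-\mu)|\le C2^{-n}$. This proves the inequality, and the inequality implies uniqueness.
\end{proof}

\subsection{Absence of cancellation}
For a finite signed measure $L$, put
\[
\|L\|_*=\sup_n\max_{\xi\in\mathcal F_n}a_n|L(\xi)|.
\]
Let $y^i\in\Lambda$, $i\in\mathbb Z/k\mathbb Z$, be periodic points of period at most $n$, close enough for their brackets to be defined. To them and to $n$ we associate the signed measure
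\begin{equation}\label{eq:L}
L(\xi)=\sum_{i}\sum_{|j|\le n^2}\Big(\xi(f^jy^i)-\xi(f^j[y^{i-1},y^i])\Big).
\end{equation}

\begin{lemma}\label{lem:cancel}
Almost surely the following holds for all $V\in\mathcal V$, $k\geq1$ and $\varepsilon>0$. If $n$ is large enough and the orbits of the $y^i$ lie in $V$, then
\[
|L(\varphi)|\geq e^{-(k\rho(V)+\varepsilon)n}\|L\|_*.
\]
\end{lemma}

\begin{proof}
Conditioning on all coefficients but one, we see that $|L(\varphi)|<\gamma\|L\|_*$ has probability at most $\gamma$. For given $V$, $k$ and $n$ there are at most $e^{(k\rho(V)+o(1))n}$ measures $L$. Apply the Borel--Cantelli lemma for each $V$, each $k$ and each rational $\varepsilon$.
\end{proof}

From now on we fix $\varphi$ satisfying the conclusions of Lemmas~\ref{lem:stability} and~\ref{lem:cancel}. We let $\mu$ be its maximizing measure, $Z$ the support of $\mu$, and $\delta$ the function given by Theorem~\ref{thm:subaction}. Then $Z$ is minimal and uniquely ergodic, and $\delta=0$ on $Z$. Until Section~\ref{sec:end} we assume that $Z$ is infinite, and we code it as in Lemma~\ref{lem:coding}, with alphabet $\mathcal A$.

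\section{The complexity of the maximizing measure}\label{sec:complexity}

\subsection{Frequencies along closed paths}

\begin{definition}
An infinite minimal subshift with an invariant probability measure $\mu$ has {\em rigid frequencies} if there are integers $\kappa\geq2$ and $m_0$ such that, for $m\geq m_0$, every word $w\in\mathcal L_{m+1}$ has frequency exactly $\mu[w]$ in every periodic point of $Z_{\kappa m}$.
\end{definition}

In particular, all the numbers $\mu[w]$ are then rational.

\begin{prop}\label{prop:rigid}
The subshift $Z$ has zero topological entropy and rigid frequencies.
\end{prop}

\begin{proof}
By \eqref{eq:holder}, $Z_R$ lies within $Ce^{-cR}$ of $Z$, and so $\delta\le Ce^{-cR}$ on $Z_R$. The indicator function of a cylinder of length $m+1$ is $Ce^{Bm}$-Lipschitz on $X$, and it extends to $M$ with the same constant. By Lemma~\ref{lem:stability} we can choose $\kappa$ so that, for large $m$,
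\begin{equation}\label{eq:close}
\sum_{w\in\mathcal L_{m+1}}|\nu[w]-\mu[w]|\le e^{-m}
\end{equation}
for every invariant probability measure $\nu$ on $Z_{\kappa m}$.

As in \cite{Mor}, zero entropy now comes from Theorem~\ref{thm:BQ}. It allows us to take $\nu$ supported on $e^{o(m)}$ points. Then $\mu$ gives mass at least $1-e^{-m}$ to a set of $e^{o(m)}$ words of length $m+1$, so its entropy is zero. By unique ergodicity and the variational principle, $p(m)=e^{o(m)}$.

The frequency of $w$ along a simple closed path of $G_{\kappa m}$ is a fraction with denominator at most $p(\kappa m)$. By \eqref{eq:close}, for large $m$ two such fractions differ by at most $2e^{-m}<p(\kappa m)^{-2}$, so they are equal. Finally, the weights that an invariant probability measure on $Z_{\kappa m}$ gives to the edges of $G_{\kappa m}$ are a convex combination of those given by simple closed paths. Hence all these measures, $\mu$ among them, give the same mass to $[w]$.
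\end{proof}

\subsection{Linear recurrence}
The next result concerns subshifts only.

\begin{prop}\label{prop:LR}
A subshift with rigid frequencies is linearly recurrent. Moreover, there is $K$ such that $g(m)\geq m/K$ for all $m$.
\end{prop}

\begin{proof}
Let $m\geq m_0$, and let $\lambda(m)>0$ be the least measure of a word in $\mathcal L_{m+1}$. Every such word occurs along every closed path of $G_{\kappa m}$, with frequency equal to its measure. Therefore
\begin{equation}\label{eq:girth}
g(\kappa m)\geq1/\lambda(m)\geq p(m+1)>m.
\end{equation}
This gives the lower bound for $g$. We obtain a linear upper bound in three steps.

\smallskip\noindent{\em Step 1: the graphs branch often.}
A word of length $R$ has measure at most $1/g(R)$. So by \eqref{eq:girth} every word in $\mathcal L_{\kappa m}$ has measure at most $\lambda(m)$. Since the subshift is infinite, one of these words has two extensions to the right, and hence $\lambda(\kappa m)\le\lambda(m)/2$. Applying the first remark with $\kappa m$ in place of $m$, we see that every word in $\mathcal L_{\kappa^2m}$ has measure at most $\lambda(m)/2$.

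Let $H(m)=-\sum_{w\in\mathcal L_m}\mu[w]\log\mu[w]$. We have shown that
$H(\kappa^2m)\geq\log2-\log\lambda(m)\geq\log2+H(m)$. The increments of $H$ are non-increasing, so
\begin{equation}\label{eq:branch}
H(m+1)-H(m)\geq\frac{\log2}{\kappa^2m}.
\end{equation}

\smallskip\noindent{\em Step 2: short paths form a tree.}
Let $R\geq\kappa m$. We claim that two paths in $G_R$ with the same initial vertex, the same final vertex, and lengths $n_2\le n_1<g(m)$ are equal. Project $G_R$ to $G_m$ by taking suffixes, and close up both paths by the same return path. Rigidity shows that each edge $w$ of $G_m$ is used exactly $(n_1-n_2)\mu[w]$ more times by the first projected path than by the second. If $n_1>n_2$, the first one uses every edge, which is impossible because $G_m$ has at least $g(m)$ edges. So the two projected paths use the same edges. They start at the same vertex and neither visits a vertex twice, so they coincide. The claim follows.

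Put $T=g(m)-1$. By the claim, the paths of length at most $T$ from a given vertex of $G_R$ form a tree whose nodes are distinct vertices of $G_R$. The number of those of length $T$ is therefore at most
\[
1+\sum_{v\in\mathcal L_R}(\mathrm{outdeg}(v)-1)=1+p(R+1)-p(R).
\]
Consider the stationary Markov chain on $G_R$ whose edge weights are given by $\mu$. The entropy of its first $T$ steps, conditional on the initial vertex, is $T(H(R+1)-H(R))$. Hence
\begin{equation}\label{eq:tree}
(g(m)-1)\big(H(R+1)-H(R)\big)\le\log\big(1+p(R+1)-p(R)\big).
\end{equation}

\smallskip\noindent{\em Step 3: the ratio $\Gamma(m)=g(m)/m$ is bounded.}
Choose $R\in[\kappa m,2\kappa m)$ with $p(R+1)-p(R)\le p(2\kappa m)/(\kappa m)$. By \eqref{eq:girth} this is at most $2\kappa\Gamma(2\kappa^2m)$. So \eqref{eq:branch} and \eqref{eq:tree} give
\[
\frac{\log 2}{2\kappa^3}\,(\Gamma(m)-1)\le\log\big(1+2\kappa\Gamma(2\kappa^2m)\big).
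\]
Thus there is $K_0\geq e$, depending only on $\kappa$, such that $\Gamma(m)\geq K_0$ implies $\Gamma(2\kappa^2m)\geq\Gamma(m)^{4\kappa^2}$. If $\Gamma(m)\geq K_0$ for some $m\geq m_0$, we get $\log\Gamma((2\kappa^2)^jm)\geq(4\kappa^2)^j$ for all $j$. This contradicts $g(R)\le(\#\mathcal A)^R$.

\smallskip
It now follows from \eqref{eq:girth} that $p(m)\le Cm$. A word of length $p(\kappa m)+\kappa m$ contains some word of length $\kappa m$ twice. It thus contains a closed path of $G_{\kappa m}$, and with it every word of $\mathcal L_{m+1}$. This is linear recurrence.
\end{proof}

\section{Periodicity of the maximizing measure}\label{sec:periodic}

In this section we prove the following.

\begin{prop}\label{prop:overlap}
If $Z$ is infinite, then $I^s(\mu)\cap I^u(\mu)\neq\emptyset$.
\end{prop}

Suppose that the two intervals are disjoint. Neither is empty, since $Z$ is infinite. Replacing $f$ by $f^{-1}$ changes neither the invariant measures nor the family \eqref{eq:L}, so we may assume that
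\[
\max I^s(\mu)<a<b<\min I^u(\mu).
\]
Over a uniquely ergodic system, the upper bound in the subadditive ergodic theorem is uniform for continuous cocycles \cite{Fur}. So for some $n_0$ we have $\|Df^{-n_0}|E^s\|<e^{an_0}$ and $\|Df^{-n_0}|E^u\|<e^{-bn_0}$ on $Z$. If $\varepsilon$ in Lemma~\ref{lem:coding} is small enough, it follows by continuity that for $x,y\in X$ and $j\geq0$,
\begin{equation}\label{eq:rates}
\begin{array}{ll}
|f^{-j}x-f^{-j}y|\le Ce^{aj}|x-y|&\text{if $x$ and $y$ agree on $[-j,\infty)$},\\[2pt]
|f^{-j}x-f^{-j}y|\le Ce^{-bj}&\text{if $x$ and $y$ agree on $(-\infty,0]$}.
\end{array}
\end{equation}

\subsection{Exchanging futures}
For $x,y,z,w\in X$ with the same symbol at time $0$, put
\[
\Delta_j\xi=\xi(f^j[x,z])-\xi(f^j[y,z])-\xi(f^j[x,w])+\xi(f^j[y,w]).
\]
We show that these differences are controlled by the distance between the two pasts alone.

\begin{lemma}\label{lem:four}
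Suppose that $\varepsilon$ is small enough, and let $s=|[x,z]-[y,z]|$. Then $|[x,w]-[y,w]|\le Cs$, and
\[
|\Delta_j\xi|\le C\|\xi\|_{C^2}\,s\,e^{-c|j|}\qquad\text{for all }j\in\mathbb Z\text{ and }\xi\in C^2(M).
\]
\end{lemma}

\begin{proof}
We may assume that $x$ and $y$ have different pasts. Let $n$ be maximal such that they agree on $[-n,0]$. By \eqref{eq:holder} and \eqref{eq:rates},
\begin{equation}\label{eq:slow}
s\geq c\,e^{-an}.
\end{equation}
For $-n\le j\le0$, use the exponential chart at $f^j[x,z]$, and denote the coordinates of $f^j[x,w]$, $f^j[y,z]$ and $f^j[y,w]$ by $u_j$, $v_j$ and $u_j+v_j+e_j$. All these vectors are $O(\varepsilon)$. By \eqref{eq:rates} and \eqref{eq:slow},
\[
|u_j||v_j|\le Cs\,e^{-(b-a)|j|},\qquad |e_{-n}|\le Ce^{-bn}\le Cs\,e^{-(b-a)n}.
\]
Since $f$ is $C^2$, we have
\begin{equation}\label{eq:rec}
e_{j+1}=Df\,e_j+O(\varepsilon|e_j|)+O(|u_j||v_j|),
\end{equation}
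with constants independent of $\varepsilon$. The vector $e_0$ is the difference of two chords of local stable manifolds. So its unstable component is at most $\epsilon_1(s+|e_0|)$, where $\epsilon_1\to0$ as $\varepsilon\to0$.

Fix $0<c_1<\min(\chi,b-a)$, and let $E=\max_{-n\le j\le0}e^{c_1|j|}|e_j|$. Sum the stable component of \eqref{eq:rec} forwards from $-n$, and the unstable component backwards from $0$. This gives $E\le Cs+C_1(\varepsilon+\epsilon_1)E$, with $C_1$ independent of $\varepsilon$. Hence $E\le Cs$ for small $\varepsilon$, and the first assertion follows.

For $-n\le j\le0$ we have $|\Delta_j\xi|\le C\|\xi\|_{C^2}(|u_j||v_j|+|e_j|)$. For $j>0$ we pair the points with the same future and use contraction. For $j<-n$ we pair the points with the same past, and use $e^{-b|j|}\le Cs\,e^{-(b-a)|j|}$.
\end{proof}

For each symbol choose a reference point $o\in X$ with that symbol at time $0$. Define
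\[
d(x,y)=|[x,o]-[y,o]|\ \text{ if }x_0=y_0=o_0,\qquad d(x,y)=\infty\ \text{ if }x_0\neq y_0.
\]
This is a distance between pasts. By Lemma~\ref{lem:four} it is comparable to $|[x,z]-[y,z]|$ for any $z$ with $z_0=x_0$. Consequently,
\begin{equation}\label{eq:contract}
d(\sigma^tx,\sigma^ty)\le Ce^{-\chi t}d(x,y)\quad\text{if $x$ and $y$ agree on $[0,t]$}.
\end{equation}
Applying Lemma~\ref{lem:four} at time $t$, we also get
\begin{equation}\label{eq:cross}
\sum_{j\in\mathbb Z}|\Delta_j\varphi|\le Ce^{-\chi t}d(x,y)\quad\text{if $z$ and $w$ agree on $[0,t]$}.
\end{equation}

\subsection{Two periodic orbits}
Since $Z$ is infinite, there are $z^1,z^2\in Z$ that agree on $(-\infty,0]$ and differ at time $1$. We close up their first returns to a small neighbourhood of the common past. In the rest of the proof $m$ is a large integer, and the constants do not depend on it.

If $d(\sigma^tz^i,z^1)\le e^{-m}$, then $\sigma^tz^i$ and $z^1$ agree on $[-cm,0]$. By Proposition~\ref{prop:LR}, such times $t$ are at least $cm$ apart, and for each $i$ there is $t\in(0,Cm]$ with $d(\sigma^tz^i,z^1)\le e^{-2m}$. So only a bounded number of the values $d(\sigma^tz^i,z^1)$, $0<t\le Cm$, lie below $e^{-m}$. We can therefore find a constant $c_0>0$ and a number $\eta\in[e^{-2m},e^{-m}]$ such that none of these values lies in $(\eta,\eta e^{c_0m}]$. Let $n_i$ be the first positive time with $d(\sigma^{n_i}z^i,z^1)\le\eta$. Then $cm\le n_i\le Cm$, and
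\begin{equation}\label{eq:gap}
d(\sigma^tz^i,z^1)>\eta e^{c_0m}\qquad(0<t<n_i).
\end{equation}
Let $p^i$ be the sequence of period $n_i$ that agrees with $z^i$ on $[1,n_i]$. It comes from a closed path of $G_R$ with $R=\lfloor cm\rfloor$, so $p^i\in Z_R\subset X$.

\begin{lemma}\label{lem:orbits}
For $i=1,2$ we have $d(\sigma^tp^i,\sigma^tz^i)\le C\eta$ when $0\le t\le n_i$, and the sum of $\delta$ over one period of $p^i$ is at most $C\eta$.
\end{lemma}

\begin{proof}
Write $z^i=PwQ$, where $P$ is the past and $w$ is the word on $[1,n_i]$. By \eqref{eq:contract}, the pasts $Pw^{k}$ and $Pw^{k-1}$ are at distance at most $C\eta e^{-\chi(k-1)n_i}$. Summing over $k$ gives $d(p^i,z^i)\le C\eta$, and the first assertion follows from \eqref{eq:contract}.

Let $A_k$ be the sum of $\delta$ over the whole orbit of $Pw^kQ$. It is finite, because this orbit converges exponentially to $Z$ in both directions. We have $A_0\geq0$ and $A_1=0$. The number $A_{k+1}-2A_k+A_{k-1}$ equals $\sum_j\Delta_j\delta=-\sum_j\Delta_j\varphi$, formed with the pasts $Pw^k,Pw^{k-1}$ and the futures $wQ,Q$. By \eqref{eq:cross} it is at most $C\eta e^{-\chi(k-1)n_i}$. Hence $A_{k+1}-A_k\le C\eta$ for all $k$. Since $A_k/k$ converges to the sum of $\delta$ over one period of $p^i$, the lemma follows.
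\end{proof}

Let $l=\lfloor R/\kappa\rfloor$. By Proposition~\ref{prop:rigid}, both $n_1$ and $n_2$ are multiples of the least common denominator of the numbers $\mu[w]$, $w\in\mathcal L_{l+1}$. This denominator is at least $p(l+1)>l$. So the least common multiple $n$ of $n_1$ and $n_2$ satisfies $cm\le n\le Cm$. Let $O_i$ be the family $(\sigma^tp^i)_{t\in\mathbb Z/n\mathbb Z}$, and let $O$ be the disjoint union of $O_1$ and $O_2$. Members with different indices are regarded as different elements. Define
\[
s=\min_{\Phi}\max_{x\in O_1}d(x,\Phi x),
\]
where $\Phi$ ranges over all bijections from $O_1$ to $O_2$.

\begin{lemma}\label{lem:s}
We have $c\,\eta e^{c_0m}\le s\le e^{-cm}$.
\end{lemma}

\begin{proof}
Every word of length $l+1$ occurs equally often in $O_1$ and in $O_2$. So there is a bijection that preserves the symbols on $[-l,0]$, and this gives the upper bound.

Now let $\Phi$ be optimal and write $\Phi(\sigma p^1)=\sigma y$. As $s$ is small, $y$ agrees with $p^1$ at times $0$ and $1$, and $d(y,p^1)\le Cs$. Since $p^1$ and $p^2$ differ at time $1$, we have $y=\sigma^tp^2$ with $0<t<n_2$. By \eqref{eq:gap} and Lemma~\ref{lem:orbits}, $d(y,p^1)\geq\eta e^{c_0m}-C\eta$.
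\end{proof}

Choose $\ell=\lfloor cm\rfloor\le R$ such that any two points with $d(x,y)\le s$ agree on $[-2\ell,0]$. By the lower bound for $g$,
\begin{equation}\label{eq:few}
\text{at most $C$ elements of $O$ have a given word on $[-\ell/2,0]$.}
\end{equation}

\subsection{Circuits}
We will reach a contradiction by improving an optimal bijection. The key step is the next lemma. Its data depend on $m$, which tends to infinity along a sequence, and we write $U\lesssim U'$ for $U\le e^{o(m)}U'$.

\begin{lemma}\label{lem:circuit}
Let $k$ be bounded, $\tau\geq cm$, $1\le\omega=o(m)$ and $s'>0$. Let $x^i,y^i\in O$, $i\in\mathbb Z/k\mathbb Z$, be points that all agree on $[-\ell,0]$, and suppose that:
\begin{enumerate}
\item[(a)] $d(y^{i-1},x^i)\le s'$;
\item[(b)] $x^i$ and $y^i$ agree on $[0,\tau]$;
\item[(c)] any two of the $y^i$ that agree on $[0,\omega]$ agree on $[0,\tau]$.
\end{enumerate}
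Then there is a permutation $\pi$ such that $x^i$ and $y^{\pi(i)}$ agree on $[0,\tau]$ and $d(x^i,y^{\pi(i)})\lesssim s'+\eta$ for all $i$.
\end{lemma}

\begin{proof}
The case $k=1$ is trivial. If $y^i$ and $y^j$ agree on $[0,\omega]$ for some $i\neq j$, then pairing $x^i$ with $y^j$ and $x^j$ with $y^i$ splits the circuit into two shorter ones that satisfy the same hypotheses. So we may assume that the $y^i$ have distinct words on $[0,\omega]$. Let $D=\max_id(y^{i-1},y^i)$, and number the points so that the maximum is attained at $i=1$. By (a) it is enough to prove that $D\lesssim s'+\eta$, and we may assume that $D>0$. Let $L$ be the measure \eqref{eq:L}.

\smallskip\noindent{\em An upper bound for $|L(\varphi)|$.}
Put $A(x)=\sum_{|j|\le n^2}\delta(f^jx)\geq0$. By Lemma~\ref{lem:orbits}, $A\lesssim\eta$ on $O$. In the sums below, the coboundary $u\circ f-u$ contributes only boundary terms of size $O(e^{-cn^2})$, which are smaller than $\eta$. So \eqref{eq:cross}, together with (a) and (b), gives
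\begin{align*}
A[x^i,y^i]+A[y^i,x^i]&\le A(x^i)+A(y^i)+C(D+s')e^{-\chi\tau}+\eta,\\
A[y^{i-1},y^i]+A[x^i,y^{i-1}]&\le A[x^i,y^i]+A(y^{i-1})+Cs'+\eta.
\end{align*}
We drop the second term on each left hand side to obtain a bound for $A[y^{i-1},y^i]$. Since $|L(\varphi)+L(\delta)|\le\eta$, we conclude that
\begin{equation}\label{eq:upper}
|L(\varphi)|\lesssim De^{-\chi\tau}+s'+\eta.
\end{equation}

\smallskip\noindent{\em A lower bound for $\|L\|_*$.}
Choose $N=o(m)$ with $N/\omega\to\infty$, and let $J=\lfloor N/(3K)\rfloor$, where $g(j)\geq j/K$ for all $j$ and $K\geq1$. Let $W$ be the set of points of $X$ that agree with $y^1$ on $[-N,\omega]$. Choose a coordinate $\zeta$ with $|\zeta(y^1)-\zeta([y^0,y^1])|\geq cD$, and let $\xi=\zeta\mathbf 1_W$ on $X$. We estimate the contribution of each time $j$ to $L(\xi)$.

At $j=0$ only the two points with index $i=1$ lie in $W$. The contribution has absolute value at least $cD$.

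If $0<|j|\le J$, none of the points lies in $W$. Otherwise a word of length at least $N/2$ would occur twice, at distance $|j|$, in the restriction of $y^1$ to $[-\ell,0]$. This contradicts the lower bound for $g$.

If $j>J$, then $f^jy^i$ and $f^j[y^{i-1},y^i]$ are both in $W$ or both outside $W$, and their distance is at most $CDe^{-\chi j}$. These times contribute $o(D)$ in total.

Finally let $j<-J$. Since $J>\omega$, whether $f^jx$ lies in $W$ depends only on the past of $x$. The contribution of $j$ is the sum over $i$ of the differences $\Delta_j\xi$ formed with $(x,y,z,w)=(y^i,y^{i-1},y^i,y^1)$, because the added terms cancel around the circuit. Fix $i$, and let $h\in[\ell,\infty]$ be maximal such that $y^{i-1}$ and $y^i$ agree on $[-h,0]$. If $|j|\le h-N$, the four points are all in $W$ or all outside $W$, and Lemma~\ref{lem:four} gives $|\Delta_j\xi|\le CDe^{-c|j|}$. If $|j|>h-N$, we pair the points with the same past and get $|\Delta_j\xi|\le Ce^{-b|j|}$. By \eqref{eq:slow}, these last terms add up to at most
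\[
Ce^{-b(h-N)}\le CDe^{-(b-a)\ell+bN}.
\]
So the times $j<-J$ also contribute $o(D)$.

Thus $|L(\xi)|\geq cD$ for large $m$. By \eqref{eq:holder} there is $N'=O(N)$ such that the distance from $W$ to $X\setminus W$ exceeds $2^{-N'}$. On $X$, the function $\xi$ is then a sum of at most $C2^{qN'}$ elements of $\mathcal F_{N'}$. As $N'=o(m)$, it follows that $D\lesssim\|L\|_*$.

\smallskip
The orbits of the $y^i$ lie in any given neighbourhood of $Z$ when $m$ is large, and $h_{\rm top}(Z)=0$. So \eqref{eq:rho} and Lemma~\ref{lem:cancel} give $\|L\|_*\lesssim|L(\varphi)|$. With \eqref{eq:upper} we get $D\lesssim De^{-\chi\tau}+s'+\eta$. Since $\tau\geq cm$, this implies $D\lesssim s'+\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:overlap}]
Call $x\in O$ a {\em branch point} if some $y\in O$ agrees with $x$ on $[-\ell,0]$ and differs from it at time $1$. The number of such pairs $(x,y)$ is bounded. Indeed, the pairs $(\sigma^{-j}x,\sigma^{-j}y)$, $0\le j\le\ell/2$, are distinct for distinct triples $(x,y,j)$, and their two members agree on $[-\ell/2,0]$. By \eqref{eq:few} there are at most $Cm$ pairs with this last property.

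Pass to a sequence of $m$ along which the number of branch points in each $O_i$ is constant, and the gaps between consecutive ones, divided by $m$, converge. Since $n\geq cm$, there are then $\gamma>0$ and $\omega=o(m)$ such that, with $t=\lfloor\gamma m\rfloor$, we have $3t\le\ell$ and
\begin{equation}\label{eq:cluster}
\text{if $x$ and $\sigma^jx$ are branch points and $0\le j\le3t$, then $j<\omega$.}
\end{equation}

Let $\Phi$ be an optimal bijection, and put $\Psi=\sigma^{-3t}\Phi\sigma^{3t}$. Consider a cycle $x^1,\dots,x^k$ of the permutation $\Phi^{-1}\Psi$ of $O_1$, and let $y^i=\Psi x^i=\Phi x^{i+1}$. Then $d(y^{i-1},x^i)\le s$, and $x^i$ and $y^i$ agree on $[-\ell,3t]$. All these points agree on $[-\ell,0]$, so $k$ is bounded by \eqref{eq:few}. We claim that for large $m$ every such cycle admits a permutation $\pi$ with
\begin{equation}\label{eq:better}
d(\sigma^{2t}x^i,\sigma^{2t}y^{\pi(i)})<s\quad\text{for all }i.
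\end{equation}
It suffices to check this for an arbitrary choice of one cycle for each $m$.

If all the points agree on $[0,2t]$, we take $\pi(i)=i-1$ and use \eqref{eq:contract}. Otherwise let $T<2t$ be maximal such that they all agree on $[0,T]$. Then all the $\sigma^Tx^i$ and $\sigma^Ty^i$ are branch points. By \eqref{eq:cluster}, two of them that agree on $[0,\omega]$ agree on $[0,3t-T]$. So they satisfy the hypotheses of Lemma~\ref{lem:circuit}, with $\tau=3t-T>t$ and $s'=Cse^{-\chi T}$. For the permutation given by that lemma, \eqref{eq:contract} yields
\[
d(\sigma^{2t}x^i,\sigma^{2t}y^{\pi(i)})\lesssim e^{-\chi(2t-T)}\big(se^{-\chi T}+\eta\big)\le se^{-2\chi t}+\eta.
\]
By Lemma~\ref{lem:s}, $\eta\le Cse^{-c_0m}$. This proves \eqref{eq:better}.

The assignments $\sigma^{2t}x^i\mapsto\sigma^{2t}y^{\pi(i)}$, taken over all cycles, form a bijection from $O_1$ to $O_2$. By \eqref{eq:better} it moves every point by less than $s$, which contradicts the definition of $s$.
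\end{proof}

\subsection{Typical maximizing measures}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The functions that satisfy the conclusions of Lemmas~\ref{lem:stability} and~\ref{lem:cancel} form a prevalent and dense subset of $C^r(M)$. Each of them has a unique maximizing measure, whose support $Z$ is minimal. If $Z$ is finite, it is a periodic orbit. If it is infinite, the two remaining assertions are Propositions~\ref{prop:rigid}, \ref{prop:LR} and~\ref{prop:overlap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $r$ be finite. The hypothesis excludes the second alternative of Theorem~\ref{thm:B}, so a prevalent and dense set of functions have a unique maximizing measure, which is periodic. The function $\theta$ in Lemma~\ref{lem:lock} can be taken arbitrarily small in $C^r$. Hence there is a $C^1$-open set $\mathcal U$ of functions with a unique, periodic maximizing measure, such that $\mathcal U\cap C^r(M)$ is dense in $C^r(M)$ for every finite $r\geq2$. Since smooth functions are dense in each $C^r(M)$, the set $\mathcal U\cap C^\infty(M)$ is open and dense in $C^\infty(M)$ as well.
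\end{proof}

\end{document}
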